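\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Nonconvex nonlocal Hamilton-Jacobi equations in random media]{Stochastic homogenization of nonconvex nonlocal Hamilton-Jacobi equations: order one is the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hamilton-Jacobi equations with a fractional diffusion of order $\sigma\ge 1$ homogenize almost surely in every stationary ergodic medium and in every dimension. The Hamiltonian may be superlinear and nonconvex, the diffusion may be fully nonlinear, and no mixing or smallness is assumed. The range of $\sigma$ is optimal: in dimension at least two, homogenization can fail for every $\sigma<1$, and also for every $\sigma$ if the coefficient of the diffusion tends to zero, however slowly.
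\end{abstract}

\maketitle

\section{Introduction.}

We study the limit as $\eps\to0$ of the solutions of
\begin{equation}\label{model}
u^\eps_t+a\Big(x,\frac x\eps,\omega\Big)(-\Delta)^{\sigma/2}u^\eps+H\Big(x,\frac x\eps,Du^\eps,\omega\Big)=0\quad\text{in }Q:=\R^N\times(0,\infty),
\end{equation}
\begin{equation}\label{initial}
u^\eps(\cdot,0)=u_0\in BUC(\R^N).
\end{equation}
Here $0<\sigma<2$, the coefficient $a$ lies between two positive constants, and $a$ and $H$ are stationary ergodic random fields in the fast variable $y=x/\eps$. The Hamiltonian need not be convex in the gradient. A typical example is
\[
H(x,y,p,\omega)=b(x,y,\omega)\,(|p|^2-1)^2-V(x,y,\omega),\qquad b\ge b_0>0 .
\]

For periodic coefficients, Bardi, Cesaroni and Topp \cite{BCT} proved that \eqref{model} homogenizes for every $\sigma$, with no convexity assumption. For first-order and viscous Hamilton-Jacobi equations, the corresponding statement is known to be false in general random media \cite{Z,FS,FFZ}. We show that for \eqref{model} the answer depends on the order of the diffusion.
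\begin{itemize}
\item For $\sigma\ge1$, almost surely $u^\eps$ converges locally uniformly to the unique solution of a deterministic problem
\[
u_t+\bar H\big(x,Du,-(-\Delta)^{\sigma/2}u\big)=0\quad\text{in }Q,\qquad u(\cdot,0)=u_0 .
\]
This holds in every dimension and in every stationary ergodic medium (Theorem \ref{main}). The main case is $\sigma=1$, where the cell problem retains the full nonconvex dependence on the gradient.
\item For every $\sigma<1$ and $N\ge2$ there are Hamiltonians in the same class for which, almost surely, $u^\eps$ does not converge. The same happens for every $\sigma$ if $a$ is replaced by any constants $\nu_\eps\to0$ (Theorem \ref{counter}).
\end{itemize}
Thus a fixed positive multiple of $(-\Delta)^{1/2}$, however small, restores stochastic homogenization without convexity, whereas a diffusion of lower order does not.

We prove the positive result for the fully nonlinear equation
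\begin{equation}\label{eq}
u^\eps_t+F\Big(x,\frac x\eps,Du^\eps,\I(u^\eps,x),\omega\Big)=0\quad\text{in }Q,
\end{equation}
where $\I(u,x)$ collects the derivatives of order $\sigma$ of $u$ in all directions, see \eqref{operator}. This includes Isaacs equations with random kernels $k(x/\eps,z/|z|,\omega)|z|^{-N-\sigma}$, and some noncoercive Hamiltonians. If $F$ does not depend on the gradient, every $\sigma\in(0,2)$ is allowed.

The ansatz $u^\eps=u+\eps^\sigma v(x/\eps)$ leads, for \eqref{model} with $\sigma=1$, to the cell problem
\[
a(x,y,\omega)\big[(-\Delta)^{1/2}v-l\big]+H(x,y,p+Dv,\omega)=c,\qquad y\in\R^N .
\]
In \cite{BCT} it is solved by means of a Lipschitz estimate which depends on the oscillation of $v$ over the torus. No such bound is at hand in a random medium. The linearized equation then has a drift which is of the same order as the diffusion and of uncontrolled size. Without convexity, there is no control problem to supply a subadditive quantity either.

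Our proof uses no gradient bound on solutions or correctors, and has three steps. First, an obstacle problem in the whole space shows that, for every $c$, the cell problem has either bounded stationary subsolutions or bounded stationary supersolutions, up to a bounded error of arbitrarily small \emph{mean} (Proposition \ref{cell}). Second, such an error can be absorbed by a smooth function which is small \emph{together with its gradient}, and hence is almost invisible to the Hamiltonian (Proposition \ref{barrier}). This is the step which requires $\sigma\geq1$. Third, one structure condition, \eqref{H1} below, makes the perturbed test function method of Evans \cite{Ev} work with unbounded gradients. It passes to the effective operator and gives comparison between semicontinuous sub- and supersolutions of the effective equation.

\smallskip

We now discuss earlier work. Stochastic homogenization of convex Hamilton-Jacobi equations goes back to \cite{So,RT} for first-order equations and to \cite{LS,KRV} for viscous ones. Positive results without convexity have used additional structure, for instance one space dimension \cite{ATY}, or finite range of dependence together with homogeneity of $H$ \cite{AC}. Jing and Zhang \cite{JZ} treat convex Hamiltonians in random media with a vanishing diffusion of the type $\eps^{\sigma-1}(-\Delta)^{\sigma/2}$, $1<\sigma<2$. By Theorem \ref{counter}, convexity cannot be dropped in that regime. Our counterexample is a variant of those of Ziliotto \cite{Z}, Feldman and Souganidis \cite{FS}, and Feldman, Fermanian and Ziliotto \cite{FFZ}. The periodic theory of \cite{BCT} was developed further for Bellman equations in \cite{CGT,CRT}.

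The closest result in random media is due to Schwab \cite{S}, for Dirichlet problems without gradient terms. He proved homogenization for the kernels $\langle A(y)z,z\rangle|z|^{-N-\sigma-2}$, using the Aleksandrov-Bakelman-Pucci (ABP) estimate of \cite{GS}. For general homogeneous kernels his theorem is conditional on a conjectured estimate of ABP type for all even kernels comparable to $|z|^{-N-\sigma}$. In that class, integral ABP estimates have since been shown to fail \cite{JX}. For the Cauchy problem, and for kernels which are Lipschitz in $y$, Theorem \ref{main} needs no such hypothesis.

Several ideas are borrowed. The use of the contact set of an obstacle problem is due to Caffarelli, Souganidis and Wang \cite{CSW}. Armstrong and Smart \cite{AS} used inf-convolutions to include gradient terms in second-order equations, where these terms are of lower order. The use of a factor $\mu<1$ to handle superlinear terms is taken from \cite{BKLT,BCT}. The sources of the entropy estimate behind Proposition \ref{barrier} are indicated in the Appendix.

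Our kernels are even and homogeneous, so the perturbed kernels allowed in \cite{BCT} are not covered. We also assume, for all $\sigma$, Lipschitz conditions on $a$ and on $p\mapsto H$ which \cite{BCT} requires only for $\sigma=1$.

\smallskip

Section \ref{secpre} contains the assumptions and examples, and Section \ref{seccomp} the comparison results. The effective operator is constructed in Section \ref{seccell}. Homogenization is proved in Section \ref{sechom} and the counterexample is given in Section \ref{seccounter}. The Appendix contains the proof of Proposition \ref{barrier}.

\section{Preliminaries}\label{secpre}

\subsection{Basic assumptions and examples.}

Let $\Sp$ be the unit sphere of $\R^N$, and put
\begin{equation}\label{operator}
\delta^2u(x,z):=u(x+z)+u(x-z)-2u(x),\qquad
\I(u,x)(\theta):=\int_0^\infty\delta^2u(x,\rho\theta)\frac{d\rho}{\rho^{1+\sigma}},\quad\theta\in\Sp .
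\end{equation}
If $u$ depends on time, the time is frozen. We normalize the surface measure $d\theta$ so that $\int_\Sp\I(u,x)\,d\theta=-(-\Delta)^{\sigma/2}u(x)$. We write $\|l\|$ for the norm of $L^1(\Sp)$, and $\langle k,l\rangle=\int_\Sp kl\,d\theta$. If $\phi\in C^2_b$, the map $x\mapsto\I(\phi,x)\in L^1(\Sp)$ is bounded and continuous. The scaling rule is
\begin{equation}\label{scaling}
\I\big(\eps^\sigma v(\cdot/\eps),\eps y\big)=\I(v,y).
\end{equation}

The probability space $(\Omega,\PP)$ carries a jointly measurable, measure preserving and ergodic action $(\tau_z)_{z\in\R^N}$. A measurable function $f(y,\omega)$ is \emph{stationary} if $f(y+z,\omega)=f(y,\tau_z\omega)$. For bounded stationary $f$, the ergodic theorem gives, almost surely,
\begin{equation}\label{ergodic}
\lim_{\eps\to0}\int_{B_R}f(x/\eps,\omega)\,dx=|B_R|\,\E f(0,\cdot)\qquad\text{for all }R>0 .
\end{equation}

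The function $F(x,y,p,l,\omega)$ is defined for $x,y,p\in\R^N$, $l\in L^1(\Sp)$ and $\omega\in\Omega$. We often omit $\omega$, and no constant in the following assumptions depends on it. Ellipticity means that, for some $0<\lambda\le\Lambda$,
\begin{equation}\label{E}\tag{{\bf E}}
\lambda\|h\|\le F(x,y,p,l)-F(x,y,p,l+h)\le\Lambda\|h\|\qquad\text{whenever }h\ge0 .
\end{equation}
It follows that $F$ is $\Lambda$-Lipschitz in $l$ and that, for all $h\in L^1(\Sp)$,
\begin{equation}\label{pucci}
F(x,y,p,l-h)\le F(x,y,p,l)+\Pu(h),\qquad \Pu(h):=\Lambda\|h^+\|-\lambda\|h^-\|=\max_{\lambda\le k\le\Lambda}\langle k,h\rangle .
\end{equation}
Next we assume that
\begin{equation}\label{H0}\tag{{\bf H0}}
\begin{split}
&(y,\omega)\mapsto F(x,y,p,l,\omega)\text{ is stationary for all }x,p,l,\\
&F(x,y,p,0,\omega)\text{ is bounded when $p$ ranges in a bounded set.}
\end{split}
\end{equation}
Finally, we assume that there is $L\ge1$ with the following property. For all $\eta\in(0,1/2)$ and $R>0$ there are $\mu\in[1-\eta,1]$ and $r>0$ such that, with $F_\mu:=F(x,y,P+p/\mu,l/\mu)$,
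\begin{equation}\label{H1}\tag{{\bf H1}}
\begin{split}
&F(x',y',P+p+q,l)\le\mu F_\mu+L\big(|x-x'|+|y-y'|\big)|F_\mu|+L|y-y'|\,\|l\|+\eta\\
&\text{whenever }|P|\le R\text{ and }|q|+|x-x'|+|y-y'|(1+|p|)\le r .
\end{split}
\end{equation}
We always take $r\le\eta$ and $Lr\le1/4$. Then, for $0\le d\le r$,
\begin{equation}\label{Gamma}
\Gamma_d(s):=\mu s+Ld|s|\quad\text{is an increasing bijection of $\R$ with slopes in }[\mu/2,2].
\end{equation}

The next lemma shows that these assumptions cover the superlinear Hamiltonians which \cite{BCT} considers in the critical case.

\begin{lema}\label{examples}
Let
\[
F=a(x,y)\,\inf_i\sup_j\big\{-\langle k^{ij}(y,\cdot),l\rangle+H^{ij}(x,y,p)\big\},
\]
with countably many stationary coefficients satisfying the following conditions uniformly in $i,j,\theta,\omega$. The functions $a$ and $k^{ij}(\cdot,\theta)$ are Lipschitz and lie between two positive constants, $H^{ij}(\cdot,\cdot,0)$ is bounded, and either all $H=H^{ij}$ satisfy {\rm(a)} or all satisfy {\rm(b)}. Here $X=(x,y)$ and $\varpi$ is a modulus of continuity.
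\begin{itemize}
\item[(a)] There are $m>1$ and $b_0,C_0>0$ such that, for $\mu\in(0,1)$ and $|p|,|p'|\le R$,
\begin{gather*}
\mu H(X,p/\mu)-H(X,p)\ge(1-\mu)(b_0|p|^m-C_0),\\
|H(X,p)-H(X',p')|\le\varpi(|X-X'|)(1+R^m)+C_0|p-p'|(1+R^{m-1}).
\end{gather*}
\item[(b)] $|H(X,p)-H(X',p')|\le\varpi\big(|x-x'|+|y-y'|(1+|p|)+|p-p'|\big)$.
\end{itemize}
Then \eqref{E}, \eqref{H0} and \eqref{H1} hold.
\end{lema}

\begin{proof}
Only \eqref{H1} needs a proof. We first find $\mu$ and $r$ such that, under the constraints in \eqref{H1},
\begin{equation}\label{Hineq}
H(X',P+p+q)\le\mu H(X,P+p/\mu)+\eta .
\end{equation}
In case (b) we take $\mu=1$ and $r$ small. In case (a) put $p'=\mu P+p$. If $r\le1-\mu$, then $|P+p+q-p'|\le(1-\mu)(R+1)$, so $H(X',P+p+q)-\mu H(X,p'/\mu)$ is at most
\[
C_R\,\varpi(r)(1+|p'|^m)+(1-\mu)\big[C_R(1+|p'|^{m-1})+C_0-b_0|p'|^m\big].
\]
If also $C_R\varpi(r)\le(1-\mu)b_0/2$, this is at most $C_R'(1-\mu)$. We choose $\mu$ close to $1$ and then $r$ small, and obtain \eqref{Hineq}.

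Now add $-\langle k(y'),l\rangle\le-\mu\langle k(y),l/\mu\rangle+C|y-y'|\|l\|$, take the inf-sup, and multiply by $a(X')$. Replacing $a(X')$ by $a(X)$ in the main term costs at most $C|X-X'||F_\mu|$. This is \eqref{H1} with $C\eta$ in place of $\eta$.
\end{proof}

Equation \eqref{model}, with $a$ Lipschitz and $H$ as in (a), is the case $F=a\,(-\langle1,l\rangle+H/a)$, because $H/a$ also satisfies (a). Condition (b) allows, for example, $H=c(y)|p|+b(y)\cdot p$ with arbitrary bounded Lipschitz $c$ and $b$.

\subsection{Notion of solution.}\label{notion}

Let $G(x,p,l)$ be continuous and satisfy \eqref{E}. We use viscosity solutions \cite{BI} in the following form.

\begin{defi}
A bounded upper semicontinuous function $u$ is a subsolution of
\begin{equation}\label{cau}
u_t+G(x,Du,\I(u,x))=0
\end{equation}
if, at every point $(x,t)$ where a $C^2$ function $\phi$ touches $u$ locally from above, we have $\I(u,x)\in L^1(\Sp)$ and $\phi_t+G(x,D\phi,\I(u,x))\le0$. Supersolutions, solutions and time-independent equations are treated in the same way.
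\end{defi}

This is equivalent to the usual definition, in which $\delta^2u$ is replaced by $\delta^2\phi$ for $\rho<\rho_0$ in \eqref{operator}. Indeed, as $\rho_0\downarrow0$ the resulting functions of $\theta$ decrease to $\I(u,x)$, and by \eqref{E} the subsolution inequality keeps them bounded in $L^1(\Sp)$. This is the argument of \cite[Lemma 3.3]{CS}.

As usual, it is also enough to check $\phi_t+G(x,D\phi,\I(\phi,x))\le0$ when $\phi\in C_b^2$ and $u-\phi$ has a strict global maximum, equal to $0$, at $(x,t)$. We may further require $\phi$ to exceed any given constant outside a large ball in space, since a bounded change of $\phi$ far away has an arbitrarily small effect on $\I(\phi,x)$. We use Perron's method and the stability of half-relaxed limits in their standard forms. Solutions in $Q$ are understood to be bounded on bounded time intervals.

\section{Comparison principle and well-posedness for a class of nonlocal operators}\label{seccomp}

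We call $G(x,p,l)$ \emph{admissible} if it satisfies \eqref{E}, if $G(x,p,0)$ is bounded for bounded $p$, and if there is $L\geq 1$ with the following property. For all $\eta\in(0,1/2)$ and $R>0$ there are $\mu\in[1-\eta,1]$ and $0<r\le\min\{\eta,1/(4L)\}$ such that
\begin{equation}\label{S}
G(x',P+p+q,l)\le\Gamma_d\big(G(x,P+p/\mu,l/\mu)\big)+Ld\|l\|+\eta,\qquad d:=|x-x'|,
\end{equation}
whenever $|P|\le R$ and $|q|+d(1+|p|)\le r$. Taking $p=0$, we see that $G$ is uniformly continuous on sets where its last two arguments are bounded. For fixed $\eps$ and $\omega$, the operator $F(x,x/\eps,p,l)$ is admissible.

The term $Ld\|l\|$ is controlled by the following nonlocal analogue of an inequality of Ishii and Lions \cite{IL}.

\begin{lema}\label{doubling}
Let $u,w$ be bounded Borel functions on $\R^N$ such that $u(x)-w(x')-|x-x'|^2/\alpha$ has a global maximum at $(x,x')$. Suppose that $l=\I(u,x)$ and $l'=\I(w,x')$ belong to $L^1(\Sp)$. Then $l\le l'$ and, for $0\le\gamma\le1/6$,
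\[
\gamma\big(\|l\|+\|l'\|\big)\le\|l'-l\|+C\min\{|u|_\infty,|w|_\infty\}^{1-\sigma/2}\,(\gamma^2/\alpha)^{\sigma/2},\qquad C=C(N,\sigma).
\]
\end{lema}

\begin{proof}
Comparing with the points $(x\pm z,x'\pm z')$ gives $\delta^2u(x,z)-\delta^2w(x',z')\le2|z-z'|^2/\alpha$. In particular $\delta^2u(x,z)\le\delta^2w(x',z)$, so $l\le l'$. For $\beta>0$ these two inequalities give
\[
\delta^2u(x,z)-\delta^2w(x',\beta z)\le\min\{2(\beta-1)^2|z|^2/\alpha,\ 8|w|_\infty\}.
\]
Integrating along a ray we get $l-\beta^\sigma l'\le C|w|_\infty^{1-\sigma/2}((\beta-1)^2/\alpha)^{\sigma/2}$. The choices $\beta^\sigma=1\pm3\gamma$ yield
\[
3\gamma|l'|\le l'-l+C|w|_\infty^{1-\sigma/2}(\gamma^2/\alpha)^{\sigma/2}\quad\text{a.e. on }\Sp.
\]
We integrate over $\Sp$ and use $\|l\|+\|l'\|\le2\|l'\|+\|l'-l\|$. The bound with $|u|_\infty$ follows on replacing $(u,w)$ by $(-w,-u)$.
\end{proof}

\begin{lema}\label{basic}
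Let $G$ be admissible, let $\eta,\mu,r$ be as in \eqref{S}, and let $\chi\in C^2_b(\R^N)$ satisfy $|D\chi|\le r/2$. Let $u,w$ be bounded Borel functions such that $\mu u(x)-\chi(x)-w(x')-|x-x'|^2/\alpha$ has a global maximum at $(x,x')$, with $\alpha\le1$. Put $d=|x-x'|$ and $\pi=2(x-x')/\alpha$. Suppose that $\I(u,x),\I(w,x')\in L^1(\Sp)$ and
\[
G\big(x,(\pi+D\chi(x))/\mu,\I(u,x)\big)\le g,\qquad G\big(x',\pi,\I(w,x')\big)\ge g' .
\]
If $d^2/\alpha$ is small enough in terms of $r,L,\lambda$, then
\[
g'\le\mu g+Ld|g|+\eta+C\|\I(\chi,x)\|+C(d^2/\alpha)^{\sigma/2},
\]
where $C$ depends only on $N,\sigma,\lambda,\Lambda,L$ and $|w|_\infty$.
\end{lema}

\begin{proof}
Let $l=\I(\mu u-\chi,x)\le l'=\I(w,x')$. We use \eqref{E}, then \eqref{S} with $P=0$, $p=\pi+D\chi$, $q=-D\chi$, and the monotonicity of $\Gamma_d$:
\begin{align*}
g'&\le G\big(x',\pi,\mu\I(u,x)\big)+\Lambda\|\I(\chi,x)\|-\lambda\|l'-l\|\\
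&\le\Gamma_d(g)+\eta+(\Lambda+1)\|\I(\chi,x)\|+Ld\|l\|-\lambda\|l'-l\| .
\end{align*}
Lemma \ref{doubling} with $\gamma=Ld/\lambda$ bounds the last two terms.
\end{proof}

In the next two proofs $\chi_R=\chi(\cdot/R)$, where $\chi\in C^2_b$ is nonnegative, vanishes on $B_1$, and exceeds $|u|_\infty+|w|_\infty$ outside $B_2$. Both $|D\chi_R|$ and $\|\I(\chi_R,\cdot)\|$ tend to $0$ uniformly as $R\to\infty$.

\begin{prop}[Cauchy problem]\label{cauchy}
Let $G$ be admissible. Let $u$ and $-w$ be bounded and upper semicontinuous on $\R^N\times[0,T)$, with $u$ a subsolution and $w$ a supersolution of \eqref{cau} for $t>0$. If $u\le w$ at $t=0$, then $u\le w$ everywhere.

For $u_0\in BUC(\R^N)$ there is a unique solution in $Q$ with initial datum $u_0$. It satisfies $|u(x,t)-u_0(x)|\le\varpi_0(t)$, for a modulus $\varpi_0$ depending on $G$ only through $\Lambda$ and the bounds on $G(x,p,0)$.
\end{prop}

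\begin{proof}
If comparison fails, there are $\gamma,M>0$ such that $u-w-\gamma/(T-t)\ge2M$ at some point. Fix $\eta<\gamma/(2T^2)$ with $\eta|u|_\infty<M/2$, and the corresponding $\mu,r$. For large $R$, the function
\[
\mu u(x,t)-w(x',t')-\chi_R(x)-\frac{\gamma}{T-t}-\frac{|x-x'|^2+|t-t'|^2}{\alpha}
\]
has a maximum larger than $M$ for all small $\alpha$, attained with $x\in \overline B_{2R}$. As $\alpha\to0$, the last term tends to $0$ at the maximum points. Moreover $t,t'>0$ for small $\alpha$, because $\mu u-w<M/2$ at time $0$. With $\tau=2(t-t')/\alpha$, Lemma \ref{basic} applies with $\mu g=-\tau-\gamma/T^2$ and $g'=-\tau$. Since $d|\tau|\to0$, we get $\gamma/T^2\le\eta+C\sup_x\|\I(\chi_R,x)\|$, which is false for large $R$.

If $\tilde u_0\in C_b^2$ and $C=\sup_x|G(x,D\tilde u_0,\I(\tilde u_0,x))|$, then $\tilde u_0\pm(|u_0-\tilde u_0|_\infty+Ct)$ are a super- and a subsolution. As $\tilde u_0$ can be taken arbitrarily close to $u_0$, Perron's method and comparison give the remaining statements.
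\end{proof}

\begin{prop}[Obstacle problem]\label{obstacle}
Let $G$ be admissible and let $A\ge\sup_y|G(y,0,0)|$. For each integer $n\ge1$, the equation
\begin{equation}\label{obs}
\min\{v/n+G(y,Dv,\I(v,y)),\ v\}=0\quad\text{in }\R^N
\end{equation}
has a unique bounded solution $v_n$. It is uniformly continuous, $0\le v_n\le nA$, and $v_n\le v_{n+1}$.
\end{prop}

\begin{proof}
Let $u$ be a bounded subsolution and $w$ a bounded supersolution. Fix $\eta,\mu,r$. The numbers
\[
M_\alpha=\sup_{y,y'}\{\mu u(y)-w(y')-|y-y'|^2/\alpha\}
\]
decrease to a finite limit $M_0$ as $\alpha\downarrow0$. Suppose that $M_0>0$. After subtracting $\chi_R(y)$, the supremum tends to $M_\alpha$ as $R\to\infty$, and for large $R$ it is attained at some $(y,y')$. It is at most $M_{2\alpha}-d^2/(2\alpha)$, where $d=|y-y'|$. Hence
\[
\limsup_{R\to\infty}d^2/\alpha\le2(M_{2\alpha}-M_\alpha),
\]
and the right side tends to $0$ with $\alpha$. Since $w\ge0$, we have $u(y)>0$. So Lemma \ref{basic} applies with $g=-u(y)/n$ and $g'=-w(y')/n$. Letting $R\to\infty$ and then $\alpha\to0$, we find $M_0\le n\eta$. As $\eta$ is arbitrary,
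\[
\lim_{h\to0}\ \sup_{|y-y'|\le h}\big(u(y)-w(y')\big)\le0 .
\]
This gives both comparison and the uniform continuity of solutions. Existence follows from Perron's method, with the subsolution $0$ and the supersolution $nA$. Finally, $v_{n+1}\geq0$ is a supersolution of \eqref{obs}.
\end{proof}

\section{The cell problems and the effective operator}\label{seccell}

In this section and the next we assume \eqref{E}, \eqref{H0}, \eqref{H1}, and
\begin{equation}\label{order}
\text{either $\sigma\ge1$, or $F$ does not depend on $p$.}
\end{equation}
Put $\iota=1$ if $\sigma=1$, and $\iota=0$ otherwise. For frozen $(x,p,l)$, the cell problem is
\[
F\big(x,y,p+\iota Dv,\,l+\I(v,y),\omega\big)=c,\qquad y\in\R^N .
\]
We solve it in the following weak sense.

\begin{defi}\label{correctors}
We write $c\in\Sigma^+(x,p,l)$ if there is $A$ such that, for every $\vartheta>0$, there are stationary functions $v,e$ with $0\le e\le A$ and $\E e(0,\cdot)\le\vartheta$ which, for every $\omega$, belong to $BUC(\R^N)$ and satisfy
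\[
F\big(x,y,p+\iota Dv,\,l+\I(v,y)\big)\ge c-e(y)\quad\text{in }\R^N
\]
in the viscosity sense. The set $\Sigma^-(x,p,l)$ is defined in the same way, with ``$\le c+e(y)$'' in place of ``$\ge c-e(y)$''.
\end{defi}

\begin{prop}[Cell problem]\label{cell}
For all $(x,p,l)$ we have $\Sigma^+(x,p,l)\cup\Sigma^-(x,p,l)=\R$.
\end{prop}

\begin{proof}
Fix $c$ and put $G_\omega(y,q,h)=F(x,y,p+\iota q,l+h,\omega)-c$. These operators are admissible, with constants independent of $\omega$. Indeed, \eqref{H1} with $p+\iota P$ in place of $P$ gives \eqref{S} up to errors bounded by $C(1-\mu+d)(\|l\|+|c|)\le C'\eta$. Let $A=\sup_{y,\omega}|G_\omega(y,0,0)|$, and let $v_n(\cdot,\omega)$ be given by Proposition \ref{obstacle}.

The admissible operators with given constants form an equicontinuous family. Give it the topology of convergence on a countable dense subset of $\R^{2N}\times L^1(\Sp)$. By stability and comparison, $v_n(y)$ depends continuously on the operator, so $v_n$ is measurable. By uniqueness it is stationary. Let $v_\infty=\lim_n v_n\in[0,\infty]$ and
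\[
\pi_0=\PP\big(v_\infty(0,\cdot)=0\big)=\lim_n\PP\big(v_n(0,\cdot)=0\big).
\]

Suppose that $\pi_0=0$. Where $v_n>0$, it is a subsolution of $G_\omega\le0$. If $v_n(y)=0$ and $\phi$ touches $v_n$ from above at $y$, then $D\phi(y)=0$ and $\I(v_n,y)$ is nonnegative and bounded. Therefore $G_\omega(y,0,\I(v_n,y))\le A$. So $v_n$ is a subsolution of
\[
G_\omega\le e:=A(1-jv_n)^+\quad\text{in }\R^N
\]
for every $j>0$. Since $\E e(0,\cdot)\to A\,\PP(v_n(0,\cdot)=0)$ as $j\to\infty$, we conclude that $c\in\Sigma^-$.

Suppose that $\pi_0>0$. If $v_\infty(0,\omega)=0$, the zero function touches every $v_n$ from below at the origin. Hence
\[
0\le G_\omega\big(0,0,\I(v_n,0)\big)\le A-\lambda\|\I(v_n,0)\| .
\]
By monotone convergence, $\int v_\infty(z,\omega)|z|^{-N-\sigma}dz<\infty$. Thus the invariant event that $v_\infty(\cdot,\omega)$ is finite almost everywhere has probability at least $\pi_0$, and so it has probability one. By stationarity and Fubini's theorem, $v_\infty(0,\cdot)<\infty$ almost surely. Now $v_n$ is a supersolution of $G_\omega\ge-e$, where $e:=v_n/n\le A$, and $\E e(0,\cdot)\to0$ as $n\to\infty$ by dominated convergence. Hence $c\in\Sigma^+$.
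\end{proof}

The errors $e$ are not small pointwise. They are absorbed by the following deterministic result, which is proved in the Appendix.

\begin{prop}[Barriers with small gradient]\label{barrier}
Given $A,R,\kappa>0$, there is $\vartheta>0$ with the following property. If $g\in C(\R^N)$, $0\le g\le A$ and $\int_{B_{R+1}}g\le\vartheta$, then there is a smooth periodic function $\zeta$ such that
\[
|\zeta|_\infty\le\kappa,\qquad\Pu(\I(\zeta,x))\le\kappa-g(x)\quad\text{for }x\in B_R .
\]
If $\sigma\ge1$, we may also require $|D\zeta|_\infty\le\kappa$.
\end{prop}

We define the effective operator by
\begin{equation}\label{Fbar}
\bar F(x,p,l):=\sup\Sigma^+(x,p,l).
\end{equation}
By Definition \ref{correctors} and Proposition \ref{cell},
\begin{equation}\label{twosides}
c<\bar F(x,p,l)\ \Longrightarrow\ c\in\Sigma^+(x,p,l),\qquad c>\bar F(x,p,l)\ \Longrightarrow\ c\in\Sigma^-(x,p,l).
\end{equation}

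\begin{lema}\label{effective}
The operator $\bar F$ is finite and admissible, and $\bar F(x,p,l)\ge\inf_{y,\omega}F(x,y,p,l,\omega)$. If $F$ depends on $l$ only through $\int_\Sp l\,d\theta$, so does $\bar F$.
\end{lema}

\begin{proof}
The lower bound follows by taking $v=e=0$, and the last statement is clear from the definition.

For an upper bound, let $c\in\Sigma^+(x,p,l)$. Fix $\chi\in C^2_b$ with $\chi(0)=0$, $|D\chi|\le1$, and $\chi=3$ outside $B_4$. Take $(v,e)$ with $\E e(0,\cdot)$ small, and $\omega$ such that \eqref{ergodic} holds for $e$. For small $\eps$, Proposition \ref{barrier} with $R=4$, $\kappa=1$ and $g=e(\cdot/\eps)$ provides a barrier $\zeta$. The function $\eps^\sigma v(\cdot/\eps)+\chi+\zeta$ then attains its global minimum at a point $\eps y\in B_4$. There $\I(v,y)\ge-\I(\chi+\zeta,\eps y)$, so \eqref{pucci} gives
\[
c-e(y)\le\sup_{|q|\le2}F(x,y,p+q,l)+\Lambda\|\I(\chi,\eps y)\|+1-e(y).
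\]
Hence $\bar F$ is finite, and bounded for bounded $(p,l)$.

Property \eqref{E} passes to $\bar F$ by using the same pair $(v,e)$ for $l$ and $l+h$. To prove \eqref{S}, let $d=|x-x'|$, $|P|\le R$ and $|q|+d\le r$. Let $c\in\Sigma^+(x',P+p+q,l)$, with an associated pair $(v,e)$. We apply \eqref{H1} with $y'=y$ and with $p+\iota Dv$ in place of $p$. Since $y'=y$, this vector may have any size. By \eqref{Gamma}, the function $\tilde v=v/\mu$ is a supersolution of
\[
F\big(x,y,P+p/\mu+\iota D\tilde v,\ l/\mu+\I(\tilde v,y)\big)\ge\Gamma_d^{-1}(c-\eta-e)\ge\Gamma_d^{-1}(c-\eta)-4e .
\]
Thus $\Gamma_d^{-1}(c-\eta)\le\bar F(x,P+p/\mu,l/\mu)$. Taking the supremum over $c$ gives \eqref{S}.
\end{proof}

\section{Homogenization for the case $\sigma\ge1$}\label{sechom}

\begin{teo}[Homogenization]\label{main}
Let $N\ge1$ and assume \eqref{E}, \eqref{H0} and \eqref{H1}. Suppose that $1\le\sigma<2$, or that $0<\sigma<1$ and $F$ does not depend on $p$. Then there is an event $\Omega_0$ of probability one such that, for all $\omega\in\Omega_0$ and $u_0\in BUC(\R^N)$, the solutions $u^\eps$ of \eqref{eq}, \eqref{initial} converge locally uniformly in $\R^N\times[0,\infty)$ to the unique viscosity solution of
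\begin{equation}\label{eff}
u_t+\bar F(x,Du,\I(u,x))=0\quad\text{in }Q,\qquad u(\cdot,0)=u_0,
\end{equation}
where $\bar F$ is the deterministic operator \eqref{Fbar}.

In particular, \eqref{model} homogenizes when $\sigma\geq1$ and $a,H$ are as in Lemma \ref{examples}{\rm(a)}, and the effective operator then has the form $\bar H(x,Du,-(-\Delta)^{\sigma/2}u)$.
\end{teo}

\begin{proof}
Let $\mathcal D$ be a countable dense subset of $\R^{2N}\times L^1(\Sp)$. For each $(x,p,l)\in\mathcal D$ and each rational $c\ne\bar F(x,p,l)$, use \eqref{twosides} to fix a sequence of pairs $(v,e)$ as in Definition \ref{correctors}, with $\E e(0,\cdot)\to0$. Let $\Omega_0$ be the event on which \eqref{ergodic} holds for all these $e$, and fix $\omega\in\Omega_0$ and $T>0$.

By Proposition \ref{cauchy}, $|u^\eps(x,t)-u_0(x)|\le\varpi_0(t)$ uniformly in $\eps$. So $|u^\eps|\le M$ on $\R^N\times[0,T]$, and the half-relaxed limits $\bar u=\limsup^*u^\eps$ and $\underline u=\liminf_*u^\eps$ both equal $u_0$ at $t=0$. By Lemma \ref{effective} and Proposition \ref{cauchy}, it suffices to prove that $\bar u$ is a subsolution and $\underline u$ a supersolution of \eqref{eff}.

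\smallskip
\noindent\emph{Step 1: choice of corrector and barrier.}
Let $\phi\in C_b^2$, with $\phi\ge M+1$ for large $|x|$, be such that $\bar u-\phi$ has a strict maximum $0$ over $\R^N\times[0,T]$ at $X_0=(x_0,t_0)$, where $0<t_0<T$. If the subsolution inequality fails, there is a rational $c$ with
\begin{equation}\label{contra}
-\phi_t(X_0)<c<\bar F\big(x_0,D\phi(X_0),\I(\phi(\cdot,t_0),x_0)\big).
\end{equation}
Below, $C$ depends only on $\phi$, $c$ and the constants $N,\sigma,\lambda,\Lambda,L$. Let $\eta$ be small, and take $\mu,r$ from \eqref{H1} with $R=|D\phi(X_0)|+1$. Since $\bar F$ is continuous, there are $(x_1,P,l_1)\in\mathcal D$ and a bounded open neighborhood $O\subset\R^N\times(0,T)$ of $X_0$ such that $c<\bar F(x_1,P,l_1)$ and
\begin{equation}\label{close}
|x-x_1|+|D\phi-P|+\|\I(\phi,x)-l_1\|+|\phi_t-\phi_t(X_0)|\le r/4\quad\text{in }O .
\end{equation}
Choose $0<\kappa\le r/4$ such that $\bar u-\phi\le-8\kappa$ outside $O$.

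Among the pairs fixed for $c\in\Sigma^+(x_1,P,l_1)$, take $(v,e)$ with $\E e(0,\cdot)$ so small that, by \eqref{ergodic}, Proposition \ref{barrier} applies to $g=2e(\cdot/\eps)$ for all small $\eps$. We obtain $\zeta=\zeta_\eps$ with
\begin{equation}\label{zeta}
|\zeta|\le\kappa,\qquad|D\zeta|\le\kappa\ \text{ if }\sigma\ge1,\qquad\Pu(\I(\zeta,x))\le\kappa-2e(x/\eps)\ \text{ for }(x,t)\in O .
\end{equation}

\smallskip
\noindent\emph{Step 2: doubling in the fast variable.}
For $\alpha>0$ consider
\[
\Phi(x,t,y)=\mu(u^\eps-\phi)(x,t)-\zeta(x)-\eps^\sigma v(y)-\eps^\sigma\frac{|y-x/\eps|^2}{\alpha}.
\]
Let $\eps\to0$ along a sequence for which $u^\eps(X_\eps)\to\bar u(X_0)$ for some $X_\eps\to X_0$. Then $\sup\Phi\ge-\kappa-o(1)$, whereas $\Phi\le-3\kappa+o(1)$ for $(x,t)\notin O$. So, for small $\eps$, the maximum is attained at some $(x,t,y)$ with $(x,t)\in O$. Put
\[
d=|y-x/\eps|,\qquad\pi=2(x/\eps-y)/\alpha .
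\]
Maximality in $y$ gives $d^2/\alpha\le v(x/\eps)-v(y)$. Since $v,e\in BUC(\R^N)$, it follows that
\begin{equation}\label{oalpha}
d+d^2/\alpha+|e(y)-e(x/\eps)|=o_\alpha(1),
\end{equation}
where $o_\alpha(1)\to0$ as $\alpha\to0$, uniformly in $\eps$.

Let $p=\mu(D\phi-P)+D\zeta+\eps^{\sigma-1}\pi$, $l=\I(\mu(u^\eps-\phi)-\zeta,x)$ and $l'=\I(v,y)$. The two viscosity inequalities are
\begin{equation}\label{two}
F\big(x,x/\eps,P+p/\mu,\I(u^\eps,x)\big)\le-\phi_t,\qquad F(x_1,y,P+\iota\pi,l_1+l')\ge c-e(y).
\end{equation}
We apply Lemma \ref{doubling} with $w=\eps^\sigma v(\cdot/\eps)$, with $\alpha\eps^{2-\sigma}$ in place of $\alpha$, and with $\gamma=2Ld/\lambda$. The powers of $\eps$ cancel, and by \eqref{scaling} we get
\begin{equation}\label{absorb}
l\le l',\qquad Ld\big(\|l\|+\|l'\|\big)\le\frac\lambda2\|l'-l\|+o_\alpha(1).
\end{equation}

\smallskip
\noindent\emph{Step 3: the contradiction.}
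We have
\[
l_1+l'=\mu\I(u^\eps,x)+(l'-l)-\I(\zeta,x)+\big(l_1-\mu\I(\phi,x)\big).
\]
So \eqref{pucci}, \eqref{close}, \eqref{zeta} and the first inequality in \eqref{two} give
\[
F_\mu:=F\Big(x,\frac x\eps,P+\frac p\mu,\frac{l_1+l'}\mu\Big)\le-\phi_t(X_0)+C\eta-\frac1\mu\Big(\lambda\|l'-l\|+2e(x/\eps)\Big).
\]
If $\sigma\ge1$, put $q=\iota\pi-p$. Then
\[
|q|+|x-x_1|\le r/2+|\iota-\eps^{\sigma-1}||\pi|,\qquad d(1+|p|)\le2d+2d^2/\alpha .
\]
The term $|\iota-\eps^{\sigma-1}||\pi|$ vanishes if $\sigma=1$, and tends to $0$ with $\eps$, for fixed $\alpha$, if $\sigma>1$. Hence \eqref{H1} applies if we take first $\alpha$ and then $\eps$ small. If $\sigma<1$ the gradients are irrelevant, and we use \eqref{H1} with $p=q=0$. In all cases, by \eqref{two} and \eqref{Gamma},
\begin{align*}
c-e(y)&\le\Gamma_r(F_\mu)+Ld\|l_1+l'\|+\eta\\
&\le-\phi_t(X_0)+C\eta-\frac\lambda2\|l'-l\|-e(x/\eps)+Ld\|l'\| .
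\end{align*}
By \eqref{oalpha} and \eqref{absorb}, $c\le-\phi_t(X_0)+C\eta+o_\alpha(1)$. This contradicts \eqref{contra} for small $\eta$ and $\alpha$.

\smallskip
\noindent\emph{Step 4: the supersolution property.}
Condition \eqref{H1} is one-sided, and the factor $\mu$ must now multiply the corrector. Let $\phi$ touch $\underline u$ strictly from below at $X_0$, with $\phi\le-M-1$ for large $|x|$, and suppose that both inequalities in \eqref{contra} are reversed. We repeat Step 1, now with $c\in\Sigma^-(x_1,P,l_1)$ and $\underline u-\phi\ge8\kappa$ outside $O$, and maximize
\[
\mu\eps^\sigma v(y)-(u^\eps-\phi)(x,t)-\zeta(x)-\eps^\sigma|y-x/\eps|^2/\alpha .
\]
As in Step 2, along a suitable sequence of $\eps$ the maximum point has $(x,t)\in O$, and \eqref{oalpha} and \eqref{absorb} hold with $l=\mu\I(v,y)$ and $l'=\I(u^\eps-\phi+\zeta,x)$. Put $\pi=2(y-x/\eps)/\alpha$ and $\tilde p=D\phi-D\zeta+\eps^{\sigma-1}\pi$. The viscosity inequalities are
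\[
F\big(x_1,y,P+\iota\pi/\mu,\,l_1+l/\mu\big)\le c+e(y),\qquad F\big(x,x/\eps,\tilde p,\I(u^\eps,x)\big)\ge-\phi_t .
\]
This time $\I(u^\eps,x)=(\mu l_1+l)+(l'-l)-\I(\zeta,x)+(\I(\phi,x)-\mu l_1)$. We use \eqref{pucci}, and then \eqref{H1} with $p=\iota\pi$ and $q=\tilde p-P-\iota\pi$ (or $q=0$ if $\sigma<1$). Its constraints hold as in Step 3. We get
\begin{align*}
-\phi_t(X_0)&\le F(x,x/\eps,\tilde p,\mu l_1+l)-\lambda\|l'-l\|-2e(x/\eps)+C\eta\\
&\le\Gamma_r\big(c+e(y)\big)+Ld\|l\|-\lambda\|l'-l\|-2e(x/\eps)+C\eta .
\end{align*}
Since $\Gamma_r(c+e(y))\le c+C\eta+2e(y)$, it follows that $-\phi_t(X_0)\le c+C\eta+o_\alpha(1)$, again a contradiction.

The statement on \eqref{model} follows from Lemmas \ref{examples} and \ref{effective}.
\end{proof}

\section{Failure of homogenization in the case $\sigma<1$}\label{seccounter}

Let $N\ge2$ and $m>1$, and put
\[
H_0(p)=|p_2|-|p_1|+\big((|p|-3)^+\big)^m .
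\]
For $\mu\in(0,1)$ we have
\[
\mu H_0(p/\mu)-H_0(p)\ge(\mu^{1-m}-1)\big((|p|-3)^+\big)^m\ge(m-1)(1-\mu)\big((|p|-3)^+\big)^m .
\]
Hence $H_0(p)-V(y,\omega)$ satisfies condition (a) of Lemma \ref{examples} whenever $V$ is bounded and Lipschitz. As in \cite{Z,FS,FFZ}, we combine the saddle of $H_0$ with rare strips in two directions.

\begin{teo}[Sharpness]\label{counter}
Let $\sigma\in(0,2)$ and let $\nu_\eps\in(0,1]$ for $\eps>0$. Suppose that $\sigma<1$, or that $\nu_\eps\to0$ as $\eps\to0$. Then there is a stationary ergodic potential $V$, with $|V|\le1$ and Lipschitz constant at most $2$, such that the solutions of
\[
u^\eps_t+\nu_\eps(-\Delta)^{\sigma/2}u^\eps+H_0(Du^\eps)-V(x/\eps,\omega)=0\quad\text{in }Q,\qquad u^\eps(\cdot,0)=0,
\]
satisfy $\liminf_{\eps\to0}u^\eps(0,1)=-1$ and $\limsup_{\eps\to0}u^\eps(0,1)=1$ almost surely.
\end{teo}

\begin{proof}
For $k\ge1$ let $\psi_k$ be a mollification of $2\dist(\cdot,2\Z)$ at scale $2^{-k}$. Then $0\le\psi_k\le2$ and $|\psi_k'|\le2$, with $|\psi_k'|=2$ at distance more than $2^{-k}$ from $\Z$. Let $C_k$ be a bound for the modulus of the fractional Laplacian of $x\mapsto\psi_k(x_1)$.

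Put $R_0=0$. Inductively choose $\ell_k\in(0,1/k]$ small and then $L_k$ large, and set $\eps_k=\ell_k/L_k$ and $R_k=k/\eps_k$, in such a way that
\begin{equation}\label{scales}
\nu_{\eps_k}C_k\ell_k^{1-\sigma}\le1/k,\qquad L_k\ge2^k(1+R_{k-1}),
\end{equation}
and the numbers $1/L_k$ are rationally independent. The first inequality is secured by the choice of $\ell_k$ if $\sigma<1$, and by that of $L_k$ if $\nu_\eps\to0$. Note that $\eps_k\to0$ and that $R_k$ increases.

Let $i(k)=1$ for odd $k$ and $i(k)=2$ for even $k$. Let $\Omega=\prod_k\R/L_k\Z$, with Haar measure and the action $(\tau_z\omega)_k=\omega_k+z_{i(k)}$. By rational independence no nontrivial character is invariant, so the action is ergodic. Define the strips
\[
S_k(\omega)=\big\{y:\ \dist\big((y_{i(k)}+\omega_k)/L_k,\Z\big)\le2^{-k}\big\}.
\]
Put $V_0=0$ and
\[
V_k=\begin{cases}\max\{V_{k-1},\,1-2\dist(\cdot,S_k)\}&\text{for odd }k,\\ \min\{V_{k-1},\,2\dist(\cdot,S_k)-1\}&\text{for even }k.\end{cases}
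\]
These functions, and $V:=\limsup_kV_k$, are stationary and $2$-Lipschitz, with values in $[-1,1]$. We have $V_k=(-1)^{k+1}$ on $S_k$, and $V_k=V_{k-1}$ at distance at least $1$ from $S_k$. By \eqref{scales}, $S_k$ meets $B_{1+R_{k-1}}$ with probability at most $2^{2-k}$. By the Borel-Cantelli lemma, almost surely $V=V_k$ on $B_{R_k}$ for all large $k$.

Fix such an $\omega$, and a nonnegative $\chi\in C_b^2$ with $\chi(0)=0$ and $\chi=2$ outside $B_1$. Let
\[
U_k(x,t)=(\gamma_k-1)t+\ell_k\psi_k\Big(\frac{x_{i(k)}}{\ell_k}+\frac{\omega_k}{L_k}\Big)+\chi(x/k),\qquad\gamma_k=C(k^{-1}+k^{-\sigma}),
\]
where $\omega_k\in[0,L_k)$ and $C$ is large. For large $k$ we have $|DU_k|\le3$.

Let $k$ be large and even, and $|x|<k$. If $x/\eps_k\in S_k$, then $V(x/\eps_k)=-1$. Otherwise $|\psi_k'|=2$ and $V\le1$. In both cases $H_0(DU_k)-V(x/\eps_k)\ge1-O(1/k)$. By \eqref{scales}, $U_k$ is a smooth strict supersolution for $|x|<k$. By comparison $|u^\eps|\le t$, so $u^{\eps_k}\le U_k$ when $|x|\ge k$ and $t\le1$. The same holds at $t=0$. Using $U_k$ as a test function, we conclude that $u^{\eps_k}\le U_k$ on $\R^N\times[0,1]$. Thus $u^{\eps_k}(0,1)\le-1+\gamma_k+2\ell_k$.

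For large odd $k$ we find in the same way that $H_0(-DU_k)-V(x/\eps_k)\le-1+O(1/k)$ for $|x|<k$. So $-U_k$ is a strict subsolution there, and $u^{\eps_k}(0,1)\ge1-\gamma_k-2\ell_k$.
\end{proof}

\section{Appendix}

We prove Proposition \ref{barrier} by duality, from an entropy bound for solutions of the adjoint equation. The adjoint point of view on maximum principles is that of Fabes and Stroock \cite{FaS}, and testing with the logarithm of a smoothed density follows Bogachev and R\"ockner \cite{BR}. The coefficients are only measurable, but their local averages have square-summable increments across scales. This step was suggested by the arguments for absolute continuity in \cite{FKP,DR}.

\begin{lema}\label{entropy}
Let $B\ge0$, with $B=0$ if $\sigma<1$. Let $\m$ be a probability measure on $\T^N$, and let $k:\T^N\times\Sp\to[\lambda,\Lambda]$ and $b:\T^N\to\R^N$ be Borel, with $|b|\le B$. Suppose that
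\begin{equation}\label{adjoint}
-\int_{\T^N}\big[\langle k(x,\cdot),\I(\zeta,x)\rangle+b\cdot D\zeta\big]\,d\m\le\Theta|\zeta|_\infty\qquad\text{for all }\zeta\in C^\infty(\T^N).
\end{equation}
Then, with $C_*=C_*(N,\sigma,\lambda,\Lambda,B)\ge1$,
\[
\int_{\T^N}g\,d\m\le C_*(1+\Theta)+\log\int_{\T^N}e^g\,dx\qquad\text{for all }g\in C(\T^N).
\]
\end{lema}

\begin{proof}
Let $P_s=e^{-s(-\Delta)^{\sigma/2}}$ and let $p_s$ be its kernel on $\R^N$. We use the classical bounds
\begin{equation}\label{kernel}
C^{-1}\le\frac{p_s(x)}{s\,(s^{1/\sigma}+|x|)^{-N-\sigma}}\le C,\qquad|Dp_s|\le Cs^{-1/\sigma}p_s .
\end{equation}
The first follows from \cite{BG}. The second follows from the first in dimensions $N$ and $N+2$, by subordination to the Gaussian kernel, as in \cite{BJ}. Define
\[
M_s=P_s\m,\qquad k_s(\cdot,\theta)=\frac{P_s(k(\cdot,\theta)\m)}{M_s}\in[\lambda,\Lambda],\qquad b_s=\frac{P_s(b\m)}{M_s}.
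\]
These functions are smooth in $x$, and $|b_s|\le B$. By \eqref{kernel}, $|\log M_s|\le C(1+|\log s|)$ for $s\le1$.

For $z=\rho\theta$, write $K(dz)=\rho^{-1-\sigma}d\rho\,d\theta$. A hat denotes translation by $z$ in $x$, with $\theta$ fixed. Integrals in $x$ are over $\T^N$. The entropy $\mathcal E(s)=\int M_s\log M_s\,dx$ satisfies
\[
J(s):=-\mathcal E'(s)=\iint(\hat M_s-M_s)(\log\hat M_s-\log M_s)\,K(dz)\,dx\ge0 .
\]
We claim that
\begin{equation}\label{claim}
\int_0^1J(s)\,ds\le C(1+\Theta).
\end{equation}
This gives $\mathcal E(s)\le C(1+\Theta)$ for $s\le1$. By Jensen's inequality, $\int gM_s\le\mathcal E(s)+\log\int e^g$, and the lemma follows as $s\to0$.

\smallskip
\noindent\emph{Step 1: testing the equation.}
Take $\zeta=P_s\log M_s$ in \eqref{adjoint}, with $s\le1$. Since $P_s$ is symmetric and commutes with translations,
\[
\iint(\hat k_s\hat M_s-k_sM_s)(\log\hat M_s-\log M_s)\,K(dz)\,dx\le Y(s)+C\Theta(1+|\log s|),
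\]
where $Y(s):=\int b_s\cdot DM_s\,dx$. Let $k^*=\hat k_s$ where $\hat M_s\ge M_s$, and $k^*=k_s$ elsewhere. Then
\begin{gather*}
\hat k_s\hat M_s-k_sM_s=k^*(\hat M_s-M_s)+(\hat k_s-k_s)\min\{M_s,\hat M_s\},\\
\min\{M_s,\hat M_s\}\,|\log\hat M_s-\log M_s|^2\le(\hat M_s-M_s)(\log\hat M_s-\log M_s).
\end{gather*}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{dissipation}
\lambda J\le(JW)^{1/2}+|Y|+C\Theta(1+|\log s|),
\end{equation}
where
\[
W(s)=\int w(s,z)\,K(dz),\qquad w(s,z)=\int\min\{M_s,\hat M_s\}\,|\hat k_s-k_s|^2\,dx .
\]

\smallskip
\noindent\emph{Step 2: $\int_0^\infty W\,ds\le C$.}
Fix $\theta$, omit it from the notation, and let $\Psi(s)=\int M_sk_s^2\,dx\in[0,\Lambda^2]$. Expanding the square and using the semigroup property, we find for $s<s'$ that
\begin{equation}\label{variance}
\Psi(s)-\Psi(s')=\int\!\!\int_{\R^N}p_{s'-s}(h)\,M_s(x)\,|k_s(x)-k_{s'}(x+h)|^2\,dh\,dx .
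\end{equation}
In particular $\Psi$ is nonincreasing, and therefore
\begin{equation}\label{frullani}
\int_0^\infty\big(\Psi(s)-\Psi(\tau s)\big)\frac{ds}s\le\Lambda^2\log\tau\qquad\text{for }\tau\ge1 .
\end{equation}

Let $z=\rho\theta$ with $\rho^\sigma\ge s$, and take $s'=2\rho^\sigma$. For every $h$, the integrand of $w(s,z)$ is at most
\[
2M_s(x)|k_s(x)-k_{s'}(x+h)|^2+2M_s(x+z)|k_s(x+z)-k_{s'}(x+h)|^2 .
\]
We average over $h\in B_\rho$. Both $h$ and $h-z$ lie in $B_{2\rho}$, where $p_{s'-s}\ge C^{-1}\rho^{-N}$. So \eqref{variance} gives
\[
w(s,z)\le C\big(\Psi(s)-\Psi(2\rho^\sigma)\big).
\]

Now let $\rho^\sigma\le s$. By \eqref{kernel}, the values of $M_s$ on the segment $[x,x+z]$ are comparable, so $w(s,z)\le C\rho^2\int M_s|Dk_s|^2dx$. Moreover,
\[
M_s(x)Dk_s(x)=\int_{\R^N}Dp_{s/2}(x-x')\,M_{s/2}(x')\big(k_{s/2}(x')-k_s(x)\big)\,dx' .
\]
The Cauchy-Schwarz inequality, \eqref{kernel} and \eqref{variance} then give
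\[
w(s,z)\le C\rho^2s^{-2/\sigma}\big(\Psi(s/2)-\Psi(s)\big).
\]

We integrate these two bounds, substituting $\rho^\sigma=\tau s$ in the first:
\[
\int_0^\infty w(s,\rho\theta)\frac{d\rho}{\rho^{1+\sigma}}\le\frac Cs\Big[\Psi(s/2)-\Psi(s)+\int_1^\infty\big(\Psi(s)-\Psi(2\tau s)\big)\frac{d\tau}{\tau^2}\Big].
\]
By \eqref{frullani}, the integral of the right side over $s>0$ is at most $C\Lambda^2$. It remains to integrate in $\theta$.

\smallskip
\noindent\emph{Step 3: the drift.}
If $\sigma<1$, then $Y=0$. If $\sigma>1$, then $|Y(s)|\le CBs^{-1/\sigma}$, which is integrable on $(0,1)$.

Let $\sigma=1$. Then $M_s$ and $M_sb_s$ are harmonic in $(x,s)\in\T^N\times(0,\infty)$. As $s\to\infty$, $M_s\to1$ and all derivatives of $M_s$ and $b_s$ decay exponentially. With $\nabla$ and $\Delta_{x,s}$ acting on both variables,
\[
\Delta_{x,s}(M_s\log M_s)=|\nabla M_s|^2/M_s,\qquad\Delta_{x,s}(M_s|b_s|^2)=2M_s|\nabla b_s|^2 .
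\]
Let $\Psi_b(s)=\int M_s|b_s|^2dx\in[0,B^2]$. Integrating these identities over $\T^N\times(s,\infty)$ gives
\[
\int_s^\infty\!\!\int\frac{|\nabla M_{s'}|^2}{M_{s'}}\,dx\,ds'=J(s),\qquad2\int_s^\infty\!\!\int M_{s'}|\nabla b_{s'}|^2\,dx\,ds'=-\Psi_b'(s).
\]
An integration by parts in $x$ shows that
\[
Y'(s)=\int\big(\partial_sb_s\cdot DM_s-(\operatorname{div}b_s)\,\partial_sM_s\big)\,dx .
\]
Since $Y(\infty)=0$, the Cauchy-Schwarz inequality yields $|Y|\le CJ^{1/2}(-\Psi_b')^{1/2}$. Also $\int_0^1(-\Psi_b')\,ds\le B^2$.

In each case, \eqref{claim} follows from \eqref{dissipation}, Step 2 and Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
Multiply $g$ by a cutoff function equal to $1$ on $B_R$ and supported in $B_{R+1}$, sum its integer translates, and take the minimum with $A$. This reduces us to $g\in C(\T^N)$ with $0\le g\le A$ and $\int_{\T^N}g\le\vartheta$. It is enough to obtain the conclusion with $4\kappa$ in place of $\kappa$. Put $B=A/\kappa$ if $\sigma\ge1$, and $B=0$ otherwise.

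\smallskip
\noindent\emph{Step 1: a small supersolution with a large drift.}
Let $\mathcal C$ be the set of triples of measures $(\m,\ k\,\m\otimes d\theta,\ b\,\m)$, where $\m$ is a probability measure on $\T^N$, $\lambda\le k\le\Lambda$ and $|b|\le B$. It is convex and weak-$*$ compact. Let $\mathcal Z=\{\zeta\in C^\infty(\T^N):|\zeta|_\infty\le\kappa\}$. The functional
\[
f=-\int_{\T^N}\big[\langle k,\I(\zeta,x)\rangle+b\cdot D\zeta+g\big]\,d\m
\]
is affine on $\mathcal Z$, and affine and continuous on $\mathcal C$. By the minimax theorem \cite{Fan},
\[
\sup_{\mathcal Z}\min_{\mathcal C}f=\min_{\mathcal C}\sup_{\mathcal Z}f=\min_{\mathcal C}\Big(\kappa\Theta-\int g\,d\m\Big),
\]
where $\Theta\in[0,\infty]$ is the best constant in \eqref{adjoint}. Put $\beta=C_*/\kappa$, and choose $\vartheta$ with $\beta e^{\beta A}\vartheta\le1$. Then $\int e^{\beta g}\le2$. When $\Theta<\infty$, Lemma \ref{entropy} applied to $\beta g$ gives $\int g\,d\m\le\kappa\Theta+2\kappa$. Hence some $\zeta\in\mathcal Z$ has $\min_{\mathcal C}f\ge-3\kappa$. Taking for $\m$ a Dirac mass and optimizing over $k$ and $b$, we obtain
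\begin{equation}\label{drift}
\Pu(\I(\zeta,x))+B|D\zeta(x)|\le3\kappa-g(x)\qquad\text{for all }x .
\end{equation}
This completes the proof if $\sigma<1$.

\smallskip
\noindent\emph{Step 2: trading the drift for a gradient bound.}
Let $\sigma\ge1$ and
\[
\tilde\zeta(x)=\min_{h\in\R^N}\{\zeta(x+h)+\kappa|h|\}.
\]
This function is periodic and $\kappa$-Lipschitz, and $|\tilde\zeta|\le\kappa$. Fix $x$ and a minimizer $h$. Then $\delta^2\tilde\zeta(x,z)\le\delta^2\zeta(x+h,z)$ for all $z$. If $h=0$, \eqref{drift} gives $\Pu(\I(\zeta,x+h))\le3\kappa-g(x)$. If $h\ne0$, then $|D\zeta(x+h)|=\kappa$, and \eqref{drift} gives
\[
\Pu(\I(\zeta,x+h))\le3\kappa-B\kappa=3\kappa-A\le3\kappa-g(x).
\]
So, for every $x$ and every measurable $k:\Sp\to[\lambda,\Lambda]$,
\[
\int\delta^2\tilde\zeta(x,z)\,k(z/|z|)\,K(dz)\le3\kappa-g(x).
\]
The integrand is bounded above by $C\min\{|z|^2,1\}$, uniformly in $x$. By Tonelli's theorem we may therefore convolve this inequality with a mollifier $\varrho$, chosen so that $\varrho*g\ge g-\kappa$. Taking the maximum over $k$, we get $\Pu(\I(\varrho*\tilde\zeta,x))\le4\kappa-g(x)$. Thus $\varrho*\tilde\zeta$ has all the required properties.
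\end{proof}

\begin{thebibliography}{00}

\bibitem{AC} S. Armstrong, P. Cardaliaguet, {\em Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions.} J. Eur. Math. Soc. 20 (2018), 797--864.

\bibitem{AS} S. Armstrong, C. Smart, {\em Stochastic homogenization of fully nonlinear uniformly elliptic equations revisited.} Calc. Var. Partial Differential Equations 50 (2014), 967--980.

\bibitem{ATY} S. Armstrong, H. V. Tran, Y. Yu, {\em Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension.} J. Differential Equations 261 (2016), 2702--2737.

\bibitem{BCT} M. Bardi, A. Cesaroni, E. Topp, {\em Cauchy problem and periodic homogenization for nonlocal Hamilton-Jacobi equations with coercive gradient terms.} Proc. Roy. Soc. Edinburgh Sect. A 150 (2020), 3028--3059.

\bibitem{BI} G. Barles, C. Imbert, {\em Second-order elliptic integro-differential equations: viscosity solutions' theory revisited.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 567--585.

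\bibitem{BKLT} G. Barles, S. Koike, O. Ley, E. Topp, {\em Regularity results and large time behavior for integro-differential equations with coercive Hamiltonians.} Calc. Var. Partial Differential Equations 54 (2015), 539--572.

\bibitem{BG} R. M. Blumenthal, R. K. Getoor, {\em Some theorems on stable processes.} Trans. Amer. Math. Soc. 95 (1960), 263--273.

\bibitem{BR} V. I. Bogachev, M. R\"ockner, {\em Regularity of invariant measures on finite and infinite dimensional spaces and applications.} J. Funct. Anal. 133 (1995), 168--223.

\bibitem{BJ} K. Bogdan, T. Jakubowski, {\em Estimates of heat kernel of fractional Laplacian perturbed by gradient operators.} Comm. Math. Phys. 271 (2007), 179--198.

\bibitem{CS} L. Caffarelli, L. Silvestre, {\em Regularity theory for fully nonlinear integro-differential equations.} Comm. Pure Appl. Math. 62 (2009), 597--638.

\bibitem{CSW} L. Caffarelli, P. E. Souganidis, L. Wang, {\em Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media.} Comm. Pure Appl. Math. 58 (2005), 319--361.

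\bibitem{CGT} A. Ciomaga, D. Ghilli, E. Topp, {\em Periodic homogenization for weakly elliptic Hamilton-Jacobi-Bellman equations with critical fractional diffusion.} Comm. Partial Differential Equations 47 (2022), 1--38.

\bibitem{CRT} A. Ciomaga, A. Rodr\'iguez-Paredes, E. Topp, {\em $C^{\sigma+\alpha}$ regularity for fractional Hamilton-Jacobi equations, and rates of convergence in periodic homogenization.} Preprint, arXiv:2610.16211.

\bibitem{DR} G. De Philippis, F. Rindler, {\em On the structure of $\mathcal A$-free measures and applications.} Ann. of Math. 184 (2016), 1017--1039.

\bibitem{Ev} L. C. Evans, {\em The perturbed test function method for viscosity solutions of nonlinear PDE.} Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 359--375.

\bibitem{FaS} E. B. Fabes, D. W. Stroock, {\em The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations.} Duke Math. J. 51 (1984), 997--1016.

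\bibitem{Fan} K. Fan, {\em Minimax theorems.} Proc. Nat. Acad. Sci. U.S.A. 39 (1953), 42--47.

\bibitem{FKP} R. Fefferman, C. Kenig, J. Pipher, {\em The theory of weights and the Dirichlet problem for elliptic equations.} Ann. of Math. 134 (1991), 65--124.

\bibitem{FFZ} W. M. Feldman, J.-B. Fermanian, B. Ziliotto, {\em An example of failure of stochastic homogenization for viscous Hamilton-Jacobi equations without convexity.} J. Differential Equations 280 (2021), 464--476.

\bibitem{FS} W. M. Feldman, P. E. Souganidis, {\em Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations.} J. Math. Pures Appl. 108 (2017), 751--782.

\bibitem{GS} N. Guillen, R. W. Schwab, {\em Aleksandrov-Bakelman-Pucci type estimates for integro-differential equations.} Arch. Ration. Mech. Anal. 206 (2012), 111--157.

\bibitem{IL} H. Ishii, P.-L. Lions, {\em Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.} J. Differential Equations 83 (1990), 26--78.

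\bibitem{JX} Y. Jiang, L. Xu, {\em A counterexample to integral Aleksandrov-Bakelman-Pucci estimates for a nonlocal operator.} Preprint, arXiv:2610.16162.

\bibitem{JZ} W. Jing, Q. Zhang, {\em Stochastic homogenization of non-local Hamilton-Jacobi-Bellman equations.} Preprint, arXiv:2608.06814.

\bibitem{KRV} E. Kosygina, F. Rezakhanlou, S. R. S. Varadhan, {\em Stochastic homogenization of Hamilton-Jacobi-Bellman equations.} Comm. Pure Appl. Math. 59 (2006), 1489--1521.

\bibitem{LS} P.-L. Lions, P. E. Souganidis, {\em Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media.} Comm. Partial Differential Equations 30 (2005), 335--375.

\bibitem{RT} F. Rezakhanlou, J. E. Tarver, {\em Homogenization for stochastic Hamilton-Jacobi equations.} Arch. Ration. Mech. Anal. 151 (2000), 277--309.

\bibitem{S} R. W. Schwab, {\em Stochastic homogenization for some nonlinear integro-differential equations.} Comm. Partial Differential Equations 38 (2013), 171--198.

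\bibitem{So} P. E. Souganidis, {\em Stochastic homogenization of Hamilton-Jacobi equations and some applications.} Asymptot. Anal. 20 (1999), 1--11.

\bibitem{Z} B. Ziliotto, {\em Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample.} Comm. Pure Appl. Math. 70 (2017), 1798--1809.

\end{thebibliography}
\end{document}
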